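\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\X}{{\mathbf X}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\ww}{{\mathbf w}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{{\mathrm{loc}}}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\title[Hydrodynamic limit of the Localized Induction Approximation]
{The hydrodynamic limit of the Localized Induction Approximation:
soliton gases and semiclassical solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{LIA; vortex filament; Schr\"odinger equations; soliton gas; semiclassical limit}
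\thanks{\textit{Mathematics Subject Classification.} 35Q55, 35Q35, 37K40, 31A05.}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the behaviour on large scales of the {\it binormal flow}
\begin{equation}\label{lia}
\X_t=\X_s\times\X_{ss},\qquad |\X_s|=1,
\end{equation}
the Localized Induction Approximation (LIA) for the motion of a thin vortex filament. Let $c$ and $\tau$ be the curvature and the torsion of the filament. Up to a phase that depends only on time, the function $\psi=c\,e^{i\int\tau\,ds}$ of Hasimoto \cite{Has} solves the focusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\psi_t+\psi_{ss}+\tfrac12|\psi|^2\psi=0 .
\end{equation}
Guti\'errez, Rivas and Vega \cite{GRV} and Guti\'errez and Vega \cite{GV} described how the curvature can blow up in a self-similar way, creating one corner or one spiral. The interaction of several singularities has since been developed as a model of turbulence, see \cite{BV}. Here we consider the opposite extreme. The filament has curvature of order one along a piece of length of order $1/\ep$, so that it carries a very large number of interacting loops. We ask which law governs it at times of order $1/\ep$.

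Two answers have been proposed. The first goes back to Betchov \cite{Be}. If $c$ and $\tau$ depend only on the slow variables $(\ep s,\ep t)$, which we call $(x,t)$, then formally
\begin{equation}\label{betchov}
(c^2)_t+(2c^2\tau)_x=0,\qquad \tau_t+(\tau^2)_x=\tfrac12(c^2)_x .
\end{equation}
This system is elliptic, and its Cauchy problem is ill-posed. Its justification is the problem of the semiclassical limit of (\ref{nls}). G\'erard \cite{Ge} solved that problem for analytic data and short times. For particular families of data the limit has been followed beyond the breakdown of (\ref{betchov}) by Riemann--Hilbert methods \cite{KMM,TVZ,JM}. We know of no result that identifies the limit for all times in a general class of non-analytic data.

The second answer regards the filament as a gas of solitons. To each point $\lambda=\xi+i\eta$ of the upper half plane $\HH$ there corresponds a soliton with torsion $\xi$ and curvature $2\eta\,{\rm sech}\,\eta(s-2\xi t)$. A collision with the soliton $\mu$ displaces it by $G(\lambda,\mu)/\eta$, where
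$$
G(\lambda,\mu)=\log\left|\frac{\lambda-\bar\mu}{\lambda-\mu}\right|^2 .
$$
The density of solitons $f(x,t,d\lambda)$ is then expected to satisfy the {\it kinetic equation}
\begin{equation}\label{kin}
f_t+(vf)_x=0,\qquad
v(\lambda)=2\xi+\frac1\eta\int_\HH G(\lambda,\mu)\,\big(v(\lambda)-v(\mu)\big)\,f(d\mu).
\end{equation}
Equations of this type were introduced by Zakharov \cite{Za} for rarefied gases and by El \cite{El} for dense ones. The form (\ref{kin}) is due to El and Kamchatnov \cite{EK}; see also \cite{ET} and the survey \cite{Su}. It is an instance of what is now called generalized hydrodynamics \cite{CDY,BCDF}. Rigorous derivations are known for hard rods \cite{BDS}, for the box-ball system \cite{CS} and, very recently, for the Toda lattice \cite{AN}. For partial differential equations, the results known to us concern special gases that admit an explicit asymptotic analysis, as in \cite{GGJMM}.

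We prove that the second answer is correct. We derive the kinetic equation from (\ref{nls}), for all times and at any density, under a hypothesis that involves only the initial data. We then verify the hypothesis for random filaments, and for the slowly modulated filaments of Betchov's problem with almost every initial torsion. For the latter this gives the semiclassical limit globally in time.

We first say how solitons are counted. Consider the system of Zakharov and Shabat \cite{ZS}
\begin{equation}\label{zs}
\phi_s={\mathcal U}\phi,\qquad {\mathcal U}=-\frac{i\lambda}2\sigma_3+{\mathcal Q},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
{\mathcal Q}=\frac12\begin{pmatrix}0&\bar\psi\\-\psi&0\end{pmatrix}.
\end{equation}
Up to a unitary change of frame, this is the spinor form of the Serret--Frenet system with curvature $c$ and complex torsion $\tau-\lambda$. Let $\psi^\ep$ be a family of solutions of (\ref{nls}). Let $\T$ be the transfer matrix of (\ref{zs}) from $s=a/\ep$ to $s=b/\ep$ at time $t/\ep$, and put
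$$
\Lambda^\ep(a,b,t;\lambda)=\ep\log\|\T\|^2 .
$$
This function is subharmonic in $\lambda$, and $0\le\Lambda^\ep\le\eta(b-a)$. For unit vectors $\vv,\ww$, the zeros of $\langle\ww,\T\vv\rangle$ are the eigenvalues of (\ref{zs}) on the arc, with boundary conditions given by $\vv$ and $\ww$. The mean of $|\log|\langle\ww,\T\vv\rangle|-\log\|\T\||$ over $\vv$ and $\ww$ is bounded by an absolute constant. Hence, for generic boundary conditions, $\Delta_\lambda\Lambda^\ep/4\pi$ is asymptotically $\ep$ times the counting measure of these eigenvalues.

Write $G\nu=\int G(\cdot,\mu)\,\nu(d\mu)$, so that $\Delta G\nu=-4\pi\nu$. We call {\it soliton density} a measurable family $f_0(x,d\lambda)$ of positive measures on $\HH$, vanishing for $|x|>L$, such that
$$
\gamma_0(x,\lambda):=\eta-Gf_0(x)(\lambda)\ge0 .
$$
The initial data $\psi^\ep(\cdot,0)$ {\it have density} $f_0$ if, for all $a<b$,
\begin{equation}\label{hyp}
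\Lambda^\ep(a,b,0;\cdot)\longrightarrow\int_a^b\gamma_0(x,\cdot)\,dx\qquad\hbox{in }L^1_\loc(\HH)\hbox{ as }\ep\to0 .
\end{equation}

We shall solve (\ref{kin}) in an integrated form. Define
$$
\nu_*=\int_\R f_0(y)\,dy,\qquad \Pi=G\nu_*,\qquad
H_0(y,\lambda)=\eta y-\int_{-\infty}^yGf_0(x)(\lambda)\,dx .
$$
Notice that $\Pi\le2L\eta$ and $\partial_yH_0=\gamma_0$. Disintegrate $f_0(y,d\lambda)\,dy=k_\lambda(dy)\,\nu_*(d\lambda)$, with $k_\lambda$ a probability measure, and for $h\in\R$ let
$$
F^-_\lambda(h)=k_\lambda\{y:H_0(y,\lambda)<h\},\qquad F^+_\lambda(h)=k_\lambda\{y:H_0(y,\lambda)\le h\}.
$$
The integrated form states that a soliton with parameter $\lambda$ moves along a level curve of a function $H(\cdot,\cdot,\lambda)$. That function is in turn determined by the distribution $\nu$ of the solitons that lie to the left of $x$ at time $t$:
\begin{equation}\label{int}
H=\eta(x-2\xi t)-G\nu,\qquad F^-(H)\,\nu_*\le\nu\le F^+(H)\,\nu_* .
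\end{equation}
Here $F^\pm(H)$ is the function $\lambda\mapsto F^\pm_\lambda(H(\lambda))$. Reformulations of this kind were found in \cite{DSY,HD}.

\begin{theorem}\label{T1}
Let $f_0$ be a soliton density. For every $(x,t)\in\R^2$ there is a unique measure $\nu=\nu(x,t)$ that satisfies (\ref{int}). Moreover:
\begin{itemize}
\item[{\it i)}] $\nu(x,t)=\int_{-\infty}^xf(y,t)\,dy$, where the $f(y,t)$ are positive measures with $Gf\le\eta$, and $f(\cdot,0)=f_0$.
\item[{\it ii)}] If $f_0^n$ are soliton densities and $H^n_0(y,\cdot)\to H_0(y,\cdot)$ in $L^1_\loc$ for every $y$, then $H^n(x,t,\cdot)\to H(x,t,\cdot)$ in $L^1_\loc$ for every $(x,t)$.
\item[{\it iii)}] If $\nu_*$ is carried by $\{|\lambda|\le R_0\}$ and $R>R_0$, then $f$ solves (\ref{kin}) with $|v|\le8R$. The first equation holds in the sense of distributions, and the second for almost every $(x,t)$ and $f(x,t)$-almost every $\lambda$.
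\end{itemize}
\end{theorem}

By {\it ii)}, the solution for an unbounded spectrum is the limit of the solutions in {\it iii)} obtained by truncating $f_0$.

We say that $f_0$ is {\it regular} if $F^-_\lambda=F^+_\lambda$ for $\nu_*$-almost every $\lambda$. This holds, for instance, if the measures $f_0(x)$ are absolutely continuous with respect to one fixed measure and $\gamma_0>0$. The following is the main result.

\begin{theorem}\label{T2}
Let $\psi^\ep$ be solutions of (\ref{nls}) with initial data in $L^2(\R)$ supported in $[-L/\ep,L/\ep]$. Assume that the data have a regular density $f_0$, and let $f$ be given by Theorem~\ref{T1}. Then, for all $t\in\R$ and $a<b$,
\begin{equation}\label{concl}
\Lambda^\ep(a,b,t;\cdot)\longrightarrow\int_a^b\big(\eta-Gf(x,t)\big)\,dx\qquad\hbox{in }L^1_\loc(\HH).
\end{equation}
If in addition
\begin{equation}\label{mass0}
\ep\int_\R|\psi^\ep(s,0)|^2\,ds\longrightarrow8\int_\HH\eta\,d\nu_*<\infty,
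\end{equation}
then the curvature $c^\ep=|\psi^\ep|$ satisfies, for all $t\in\R$ and $a<b$,
\begin{equation}\label{mass}
\int_a^bc^\ep(x/\ep,t/\ep)^2\,dx\longrightarrow8\int_a^b\!\int_\HH\eta\,f(x,t,d\lambda)\,dx .
\end{equation}
\end{theorem}

Theorem~\ref{T2} is deterministic. It requires no invariant measure and no closeness to equilibrium. Its first application is to the problem of Betchov.

\begin{theorem}\label{T3}
Let $c_0$ and $\bar\tau$ be continuous on $[-L,L]$, with $c_0>0$ in $(-L,L)$. Let $\tau_0=\bar\tau+\delta W$, where $\delta>0$ and $W$ is a fractional Brownian motion with any Hurst index $\alpha\in(0,1)$ and $W(-L)=0$. For $\ep=1/n$, $n\in\mathbb N$, let $\psi^\ep$ solve (\ref{nls}) with
$$
\psi^\ep(s,0)=c_0(\ep s)\exp\Big(i\int_0^s\tau_0(\ep s')\,ds'\Big)\quad\hbox{if }|s|\le L/\ep,\qquad
\psi^\ep(s,0)=0\quad\hbox{otherwise}.
$$
Then, almost surely, (\ref{concl}) and (\ref{mass}) hold for all $t\in\R$. The limit $f$ solves the kinetic equation (\ref{kin}), and $f_0(x)$ is the measure
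\begin{equation}\label{weyl}
\frac{\eta\,d\eta}{2\pi\sqrt{c_0(x)^2-\eta^2}}\qquad\hbox{on the segment }\ \xi=\tau_0(x),\ \ 0<\eta<c_0(x).
\end{equation}
\end{theorem}

The function $u(x,t)=\psi^\ep(x/\ep,t/\ep)$ solves $i\ep u_t+\ep^2u_{xx}+\frac12|u|^2u=0$, with amplitude and phase at $t=0$ that do not depend on $\ep$. Thus Theorem~\ref{T3} gives the semiclassical limit of $|u|^2$ for all times, for a set of initial torsions of full measure, and these torsions can have any H\"older exponent smaller than one. We shall see that this limit converges as $\delta\to0$, and that in general it does not converge to a solution of (\ref{betchov}).

The second application is to stationary random fields. Given a bounded stationary ergodic process $\omega:\R\to\C$, its Lyapunov exponent $\gamma(\lambda)$ is the almost sure limit of $S^{-1}\log\|\T\|^2$ as $S\to\infty$. Here $\T$ is the transfer matrix of (\ref{zs}) over $[0,S]$ with $\psi=\omega$.

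\begin{theorem}\label{T4}
Let $-L=x_0<\dots<x_n=L$. Let $\omega_1,\dots,\omega_n$ be bounded stationary ergodic processes whose Lyapunov exponents $\gamma_j$ are positive outside a countable subset of $\HH$. Let $\vartheta_j$ be uniformly distributed angles, independent of each other and of these processes. Take $\psi^\ep(s,0)=e^{i\vartheta_j}\omega_j(s)$ if $x_{j-1}\le\ep s<x_j$, and $\psi^\ep(s,0)=0$ elsewhere. Then (\ref{concl}) and (\ref{mass}) hold in probability, with $f_0(x)=\Delta\gamma_j/4\pi$ for $x_{j-1}\le x<x_j$.
\end{theorem}

The proof of Theorem~\ref{T2} does not follow individual solitons. It uses the transfer matrix of the Lax pair between a point at time $t/\ep$ and a point $y/\ep$ of the initial filament. This matrix is an entire function of $\lambda$, so the logarithm of its norm is subharmonic. In the limit we obtain that
$$
|H(x,t,\cdot)-H_0(y,\cdot)|\quad\hbox{is subharmonic for every }y\in\R .
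$$
These conditions are equivalent to the inequalities in (\ref{int}). They play the role that Kruzhkov's entropy conditions play for a scalar conservation law.

Section~\ref{proofs} contains the proofs of Theorem~\ref{T2} and of Theorem~\ref{T1}, except for part {\it iii)}, which is proved in Section~\ref{properties}. Theorem~\ref{T3} is proved in Section~\ref{semi}. In Section~\ref{further} we prove Theorem~\ref{T4}, and we discuss the limit $\delta\to0$ and the self-similar solutions of (\ref{kin}).

We close with some notation. Matrices are denoted by calligraphic letters, $\|\cdot\|$ is the operator norm, and $\e_1,\e_2$ is the canonical basis of $\C^2$. The Laplacian always acts in $\lambda$, and $w_+=\max(w,0)$. Functions of $\lambda$ that agree almost everywhere are identified. We denote by $\D$ the space of differences of locally bounded subharmonic functions on $\HH$. An element of $\D$ has a value at {\it every} point, namely the limit of its averages over small discs, and an inequality between elements of $\D$ that holds almost everywhere holds everywhere.

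\section{Proofs of the Theorems}\label{proofs}

We use three facts from potential theory. The first two are classical, see \cite{Ra} and \cite[Section 3.2]{Ho}.
\begin{itemize}
\item[(P1)] A subharmonic function on $\HH$ that is bounded above by a Green potential is nonpositive. A nonnegative superharmonic function that is bounded above by a Green potential is itself a Green potential.
\item[(P2)] A sequence of nonnegative superharmonic functions either tends to $+\infty$ locally uniformly, or has a subsequence that converges in $L^1_\loc$. Limits in $L^1_\loc$ of subharmonic functions are subharmonic, and the Laplacians converge vaguely.
\item[(P3)] If $w\in\D$, then $w_+\in\D$. As measures, $\Delta w_+=\Delta w$ on $\{w>0\}$, $\Delta w_+=0$ on $\{w<0\}$, and $\Delta w_+\ge0$ on $\{w=0\}$.
\end{itemize}
Property (P3) combines the locality of the Riesz measure in the fine topology with Kato's inequality, see \cite{BT,Fu,BP}. It has two consequences that we use repeatedly. If $u,w\in\D$ and $\max(u,w)$ is subharmonic, then $\Delta u\ge0$ on $\{u>w\}$. If $w\in\D$ and $\Delta w\ge0$ on $\{w>0\}$, then $w_+$ is subharmonic.

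\subsection{The limit problem}\label{limit}

We abbreviate $H_0(y,\cdot)$ to $H_0(y)$. By definition,
\begin{equation}\label{lapH0}
\Delta H_0(y)=4\pi\,k_\lambda((-\infty,y])\,\nu_* .
\end{equation}
Also, $H_0(y)=\eta y$ for $y\le-L$ and $H_0(y)=\eta y-\Pi$ for $y\ge L$. The next lemma is the key step.

\begin{lemma}\label{key}
Let $A,B\in L^\infty_\loc(\HH)$, and assume that
\begin{equation}\label{maxsub}
\max\big(A-H_0(y),\,B+H_0(y)\big)\quad\hbox{is subharmonic for every }y\in\R .
\end{equation}
Then $A,B\in\D$ and, with $Z=(A-B)/2$,
$$
\Delta A\ge4\pi F^-(Z)\,\nu_*,\qquad \Delta B\ge-4\pi F^+(Z)\,\nu_* .
$$
\end{lemma}

\begin{proof}
On a given compact set, the maximum in (\ref{maxsub}) equals $A-\eta y$ if $y$ is very negative, and $B-\Pi+\eta y$ if $y$ is very positive. Hence $A$ and $B-\Pi$ are subharmonic. In particular $A,B\in\D$, and the singular parts of $\Delta A$ and $\Delta B$ with respect to $\nu_*$ are nonnegative. Let $4\pi A_*$ and $4\pi B_*$ be the densities of the absolutely continuous parts.

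The first entry in (\ref{maxsub}) is the larger one exactly where $Z>H_0(y)$. From (P3) and (\ref{lapH0}) we obtain, for $\nu_*$-almost every $\lambda$ and all rational $y$,
\begin{eqnarray*}
H_0(y,\lambda)<Z(\lambda)&\Longrightarrow& A_*(\lambda)\ge k_\lambda((-\infty,y]),\\
H_0(y,\lambda)>Z(\lambda)&\Longrightarrow& B_*(\lambda)\ge-k_\lambda((-\infty,y]).
\end{eqnarray*}
The function $H_0(\cdot,\lambda)$ is continuous, nondecreasing and onto $\R$. Thus $\{y:H_0<Z\}$ is an open half line and $\{y:H_0\le Z\}$ is a closed half line. Letting $y$ tend to their end points gives $A_*\ge F^-(Z)$ and $B_*\ge-F^+(Z)$.
\end{proof}

Fix $(x,t)$ and write $h=\eta(x-2\xi t)$.

\begin{lemma}\label{entropy}
A function $H\in L^1_\loc(\HH)$ satisfies (\ref{int}) for some measure $\nu$ if and only if
\begin{equation}\label{ent}
0\le h-H\le\Pi\qquad\hbox{and}\qquad|H-H_0(y)|\ \hbox{ is subharmonic for every }y\in\R .
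\end{equation}
If $H$ and $H'$ satisfy (\ref{int}) at two points $(x,t)$ and $(x',t')$, then $(H-H')_+$ is subharmonic.
\end{lemma}

\begin{proof}
Assume (\ref{ent}). Lemma~\ref{key} with $A=H$ and $B=-H$ shows that $\nu=\Delta H/4\pi$ satisfies the inequalities in (\ref{int}). By (P1), $h-H=G\nu$.

Conversely, assume (\ref{int}). Then $0\le\nu\le\nu_*$, which gives the first part of (\ref{ent}). On $\{H>H_0(y)\}$ we have $F^-(H)\ge k_\lambda((-\infty,y])$, and on $\{H<H_0(y)\}$ we have $F^+(H)\le k_\lambda((-\infty,y])$. By (\ref{lapH0}) and (P3), both $(H-H_0(y))_+$ and $(H_0(y)-H)_+$ are subharmonic.

Finally, on $\{H>H'\}$ we have $F^-(H)\ge F^+(H')$, and so $\Delta H\ge\Delta H'$ there. The last assertion follows from (P3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}, except for part iii)]\

\noindent{\bf Uniqueness.} If $H$ and $H'$ solve (\ref{int}) at the same point, then $(H-H')_+$ is subharmonic and bounded by $\Pi$. It vanishes by (P1), and so does $(H'-H)_+$.

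\noindent{\bf Existence.} We use a variational problem of the type introduced by Lax and Levermore \cite{LL}, see also \cite{KT}. Let $K\subset\HH$ be compact, and let $N$ be the finite measure $f_0(y,d\lambda)\,dy$ on $[-L,L]\times K$. For a Borel function $\theta$ with values in $[0,1]$, let $\nu_\theta$ be the projection of $\theta N$ to $K$, and set
$$
{\mathcal E}(\theta)=\frac12\int G\nu_\theta\,d\nu_\theta+\int\big(H_0(y,\lambda)-h(\lambda)\big)\,\theta\,dN .
$$
The Green energy is positive definite, so ${\mathcal E}$ is convex. It is continuous on $L^2(N)$ by Schur's test, because $\Pi$ is bounded on $K$. Hence it has a minimizer $\theta$. Put $H_K=h-G\nu_\theta$. The first variation shows that, $N$-almost everywhere, $\theta=1$ where $H_0<H_K$ and $\theta=0$ where $H_0>H_K$. Thus the inequalities in (\ref{int}) hold on $K$. As in Lemma~\ref{entropy}, $|H_K-H_0(y)|$ is subharmonic in the interior of $K$. Now let $K$ exhaust $\HH$. Since $0\le G\nu_\theta\le\Pi$, a subsequence of $H_K$ converges in $L^1_\loc$ by (P2), and the limit satisfies (\ref{ent}).

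\noindent{\bf Part {\it ii)}.} We have $\Pi^n=\eta L-H_0^n(L)\to\Pi$. By (P2), every subsequence of $H^n$ has a convergent subsequence. Its limit satisfies (\ref{ent}), and therefore equals $H$.

\noindent{\bf Part {\it i)}.} Fix $t$ and let $x<x'$. The subharmonic function $(H(x)-H(x'))_+$ is bounded by $\Pi$, so it vanishes. Then $H(x')-H(x)$ equals its own positive part, and is subharmonic. It follows that
\begin{equation}\label{mono}
\nu(x)\le\nu(x'),\qquad 0\le H(x')-H(x)\le\eta(x'-x).
\end{equation}
In particular $x\mapsto H$ is Lipschitz with values in $L^2_\loc$. Its derivative $\gamma(x,t,\cdot)$ exists for almost every $x$, is subharmonic, and satisfies $0\le\gamma\le\eta$. Put $f=\Delta\gamma/4\pi$. Then $\nu(x')-\nu(x)=\int_x^{x'}f$, and $Gf\le\eta-\gamma$ by the Riesz decomposition. Both sides of this inequality have the integral $G(\nu(x')-\nu(x))$ over $[x,x']$, so equality holds for almost every $x$. As $x\to-\infty$ we have $F^+(H)\to0$ pointwise, and hence $\nu\to0$. Finally, $H_0(x)$ satisfies (\ref{ent}) when $t=0$, so that $f(\cdot,0)=f_0$.
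\end{proof}

\subsection{Convergence of the spectrum}\label{spectrum}

We now prove (\ref{concl}). The flow of (\ref{nls}) is continuous on $L^2(\R)$, uniformly on bounded intervals of time \cite{Ts}. So we can replace the data by smooth functions with the same bound on their support, in such a way that the solution changes in $L^2$ by at most $e^{-1/\ep^2}$ for times up to $\ep^{-2}$. By Duhamel's formula, the transfer matrices that define $\Lambda^\ep$ then change by $o(1)$, locally uniformly in $\lambda$. Their norms are at least one, so neither the hypotheses nor the conclusions of Theorem~\ref{T2} are affected. From now on $\psi^\ep$ is in the Schwartz class at each time.

We recall some standard facts, see \cite{ZS,FT}. Equation (\ref{nls}) is the compatibility condition of (\ref{zs}) and
\begin{equation}\label{time}
\phi_t=\big(-\lambda\,{\mathcal U}-i\sigma_3({\mathcal Q}_s-{\mathcal Q}^2)\big)\phi .
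\end{equation}
For two points $z=(x,t)$ and $z'=(x',t')$, let $\T(z,z')$ be the matrix that sends the value of a solution of (\ref{zs}), (\ref{time}) at $z'/\ep$ to its value at $z/\ep$. It is an entire function of $\lambda$ with determinant one. The two equations have the Jost solutions
$$
\phi^\pm(s,t)=e^{\pm i(\lambda s-\lambda^2t)/2}\,m^\pm(s,t),\qquad
\lim_{s\to-\infty}m^-=\e_1,\qquad\lim_{s\to+\infty}m^+=\e_2,
$$
which are holomorphic in $\lambda\in\HH$. Their Wronskian $w(\lambda)=\det(\phi^-,\phi^+)$ does not depend on $(s,t)$, and is not identically zero. From (\ref{zs}) we get $|\partial_s\log|\phi|^2|\le\eta$ for every solution, and therefore $|m^\pm|\le1$. Evaluating at $z/\ep$, define
$$
P_\pm^\ep(z)=-\ep\log|m^\pm|^2,\qquad \Pi^\ep=-\ep\log|w|^2 .
$$
These functions are superharmonic in $\lambda$. Since $|w|\le|m^-||m^+|$, they satisfy
\begin{equation}\label{PP}
P^\ep_\pm(z)\ge0,\qquad P^\ep_-(z)+P^\ep_+(z)\le\Pi^\ep .
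\end{equation}
With $h=\eta(x-2\xi t)$ we also set
$$
A^\ep(z)=\ep\log|\phi^-|^2=h-P_-^\ep(z),\qquad
B^\ep(z)=\ep\log|\phi^+/w|^2=-h-P_+^\ep(z)+\Pi^\ep .
$$

\begin{lemma}\label{initial}
For every $y\in\R$, the following limits hold in $L^1_\loc(\HH)$:
\begin{equation}\label{jost0}
A^\ep(y,0)\to H_0(y),\qquad B^\ep(y,0)\to-H_0(y),\qquad\Pi^\ep\to\Pi .
\end{equation}
\end{lemma}

\begin{proof}
Write $\T(b,a)$ for $\T((b,0),(a,0))$. By (P2) it is enough to prove convergence locally in measure. Let $y>-L$. The initial datum vanishes to the left of $-L/\ep$, so
$$
\|\T(y,-L-1)\|^2\le e^{\eta/\ep}\,|\T(y,-L)\e_1|^2+e^{-\eta/\ep}\,\|\T(y,-L)\|^2 .
$$
By (\ref{hyp}), the last term is exponentially smaller than the left hand side. Hence $\ep\log|\T(y,-L)\e_1|^2$ has the same limit as $\ep\log\|\T(y,-L)\|^2$, which is $H_0(y)+\eta L$. Since $\phi^-=e^{i\lambda L/2\ep}\e_1$ at $s=-L/\ep$, the first limit follows. It is trivial for $y\le-L$.

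The same argument at the right end gives $\ep\log|\phi^+|^2\to-\Pi-H_0(y)$. Finally, $w=e^{i\lambda L/\ep}\,\T(L,-L)_{11}$. In passing from $\T(L,-L)$ to $\T(L+1,-L-1)$, the modulus of the entry $(1,1)$ is multiplied by $e^{\eta/\ep}$, and those of the other entries by at most one. So (\ref{hyp}) gives $\ep\log|\T(L,-L)_{11}|^2\to2\eta L-\Pi$, that is $\Pi^\ep\to\Pi$.
\end{proof}

\begin{lemma}\label{norm}
Suppose that, along a sequence $\ep\to0$, the functions $A^\ep$ and $B^\ep$ converge in $L^1_\loc$ at the points $z$ and $z'$, and that $A(z')+B(z')=0$ for the limits. Then
$$
\ep\log\|\T(z,z')\|^2\longrightarrow\max\big(A(z)-A(z'),\,B(z)-B(z')\big)\qquad\hbox{in }L^1_\loc .
$$
\end{lemma}

\begin{proof}
The matrix $\T(z,z')$ maps $\phi^\pm(z'/\ep)$ to $\phi^\pm(z/\ep)$. This gives the lower bound
$$
\ep\log\|\T(z,z')\|^2\ge\max\big(A^\ep(z)-A^\ep(z'),\,B^\ep(z)-B^\ep(z')\big).
$$
It also shows that, where $w\ne0$,
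$$
w\,\T(z,z')\vv=\det\big(\vv,\phi^+(z'/\ep)\big)\,\phi^-(z/\ep)-\det\big(\vv,\phi^-(z'/\ep)\big)\,\phi^+(z/\ep).
$$
Therefore
$$
\ep\log\|\T(z,z')\|^2\le\max\big(A^\ep(z)+B^\ep(z'),\,B^\ep(z)+A^\ep(z')\big)+\ep\log4 .
$$
The two bounds have the same limit, because $B(z')=-A(z')$.
\end{proof}

\begin{proof}[Proof of (\ref{concl})]
Fix $z=(x,t)$. By (\ref{PP}), Lemma~\ref{initial} and (P2), every sequence $\ep\to0$ has a subsequence along which $P^\ep_\pm(z)\to P_\pm$ in $L^1_\loc$, with $P_\pm\ge0$ and $P_-+P_+\le\Pi$. Then $A^\ep(z)$ and $B^\ep(z)$ converge to the locally bounded functions
$$
A=h-P_-,\qquad B=-h-P_++\Pi,\qquad\hbox{and}\qquad 0\le A+B\le\Pi .
$$
Apply Lemma~\ref{norm} with $z'=(y,0)$. Since $\T(z,z')$ is holomorphic in $\lambda$, the function $\ep\log\|\T(z,z')\|^2$ is subharmonic, and so is its limit. This is precisely condition (\ref{maxsub}). Lemma~\ref{key} now gives
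$$
\Delta(A+B)\ge-4\pi\big(F^+(Z)-F^-(Z)\big)\,\nu_* ,
$$
and the right hand side vanishes because $f_0$ is regular. So $A+B$ is subharmonic and lies between $0$ and $\Pi$. By (P1), $B=-A$.

Condition (\ref{maxsub}) now says that $|A-H_0(y)|$ is subharmonic for every $y$. Also $0\le h-A\le\Pi$. By Lemma~\ref{entropy} and uniqueness, $A=H(x,t,\cdot)$. The limit does not depend on the subsequence, and we conclude that for every $z=(x,t)$
\begin{equation}\label{jostt}
A^\ep(z)\to H(z),\qquad B^\ep(z)\to-H(z),\qquad P^\ep_-(z)\to G\nu(z),\qquad P_+^\ep(z)\to G(\nu_*-\nu(z)).
\end{equation}
Finally, Lemma~\ref{norm} with $z=(b,t)$ and $z'=(a,t)$ gives $\Lambda^\ep(a,b,t)\to|H(b,t)-H(a,t)|$. By (\ref{mono}) and Theorem~\ref{T1} {\it i)}, this is (\ref{concl}).
\end{proof}

\subsection{Convergence of the curvature}\label{curvature}

We finish the proof of Theorem~\ref{T2}. Fix $z=(x,t)$, and let $M^\ep_-$ and $M^\ep_+$ be the integrals of $\ep|\psi^\ep(s,t/\ep)|^2$ over $s<x/\ep$ and $s>x/\ep$. For fixed $\ep$, the expansion of the Jost solutions for large $\lambda$ (see \cite{FT}) gives
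$$
\lim_{r\to\infty}2r\,P^\ep_\pm(z)(ir)=M^\ep_\pm .
$$
Let $\nu^\ep_\pm=-\Delta P^\ep_\pm(z)/4\pi$. Then $G\nu^\ep_\pm\le P^\ep_\pm(z)$, and $rG(ir,\mu)\to4\,{\rm Im}\,\mu$ as $r\to\infty$. By Fatou's lemma, $8\int\eta\,d\nu^\ep_\pm\le M^\ep_\pm$. By (\ref{jostt}), the measures $\nu^\ep_-$ and $\nu^\ep_+$ converge vaguely to $\nu(z)$ and $\nu_*-\nu(z)$. Hence
$$
\liminf_{\ep\to0}M^\ep_-\ge8\int\eta\,d\nu(z),\qquad
\liminf_{\ep\to0}M^\ep_+\ge8\int\eta\,d\big(\nu_*-\nu(z)\big).
$$
The conservation of the $L^2$ norm and (\ref{mass0}) show that $M^\ep_-+M^\ep_+$ converges to the sum of the two right hand sides. So each term converges, and (\ref{mass}) follows. \qed

\begin{remark}
Apart from the reduction to smooth data, the support of the data was used only in Lemma~\ref{initial}. Thus Theorem~\ref{T2} also holds for data in the Schwartz class, such as multisolitons, if (\ref{hyp}) is replaced by (\ref{jost0}).
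\end{remark}

\section{Properties of the solutions of the kinetic equation}\label{properties}

In this section we prove part {\it iii)} of Theorem~\ref{T1}. The density $f_0$ need not be regular. We first show that the speed of propagation is finite. Let $D=\{\lambda\in\HH:|\lambda|\le2R\}$.

\begin{proposition}\label{speed}
Under the hypothesis of Theorem~\ref{T1} iii), for all $x,t,t'\in\R$,
\begin{equation}\label{cone}
H(x-8R|t'|,t)\le H(x,t+t')\le H(x+8R|t'|,t)\qquad\hbox{in }D .
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be the potential of a signed measure bounded by $\nu_*$. It is harmonic for $|\lambda|>R_0$, and it tends to zero on the real axis and at infinity. The maximum principle gives
\begin{equation}\label{ext}
|u|\le M\eta\ \hbox{ on }|\lambda|=R\qquad\Longrightarrow\qquad|u|\le M\eta\,R^2/|\lambda|^2\ \hbox{ for }|\lambda|\ge R .
\end{equation}
From (\ref{mono}) and (\ref{ext}) we get, for $x<x'$,
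\begin{equation}\label{lower}
H(x',t)-H(x,t)\ge\tfrac34\,\eta\,(x'-x)\qquad\hbox{on }|\lambda|=2R .
\end{equation}
Next let $g=H(x,t+t')-H(x,t)$ and $M=\sup_D|g|/\eta$, which is finite. By Lemma~\ref{entropy}, $|g|$ is subharmonic, so $M$ equals the supremum over the arc $|\lambda|=2R$. Apply (\ref{ext}) to $u=g+2\xi\eta t'$. We obtain
$$
M\le4R|t'|+\tfrac14\big(M+2R|t'|\big),\qquad\hbox{that is}\qquad M\le6R|t'| .
$$
Together with (\ref{lower}), this proves (\ref{cone}) on $|\lambda|=2R$. The positive parts of the differences in (\ref{cone}) are subharmonic and are $O(\eta)$ near the real axis. Hence they vanish in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} iii)]
By (\ref{mono}), (\ref{cone}) and (\ref{ext}), the map $(x,t)\mapsto H$ is Lipschitz with values in $L^2_\loc$, and so it is differentiable almost everywhere. At a point of differentiability put
$$
\gamma=\partial_xH,\qquad\Omega=-\partial_tH,\qquad f=\Delta\gamma/4\pi,\qquad j=\Delta\Omega/4\pi .
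$$
Then $f_t+j_x=0$ in the sense of distributions. Passing to the limit in difference quotients, Lemma~\ref{entropy} and (\ref{cone}) give
\begin{equation}\label{dir}
|\Omega-q\gamma|\ \hbox{ is subharmonic for every }q\in\R,\qquad|\Omega|\le8R\gamma\ \hbox{ in }D .
\end{equation}
In particular $8R\gamma\pm\Omega$ are subharmonic in the interior of $D$, and outside $\{|\lambda|\le R_0\}$ both $\gamma$ and $\Omega$ are harmonic. So $\Omega\in\D$, and $j=vf$ with $|v|\le8R$. By (\ref{ext}), the functions $\eta-\gamma$ and $2\xi\eta-\Omega$ tend to zero on the real axis and at infinity. Therefore
\begin{equation}\label{dress}
\gamma=\eta-Gf,\qquad\Omega=2\xi\eta-G(vf).
\end{equation}
By (\ref{dir}) and (P3), the following holds $f$-almost everywhere and for all rational $q$: we have $v\ge q$ where $\Omega>q\gamma$, and $v\le q$ where $\Omega<q\gamma$. Hence $\Omega=v\gamma$ where $\gamma>0$. Where $\gamma=0$, both sides vanish by (\ref{dir}). Inserting (\ref{dress}) in $\Omega=v\gamma$ gives the second equation in (\ref{kin}).
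\end{proof}

\section{Semiclassical solutions of the cubic non-linear Schr\"odinger equation}\label{semi}

In this section we prove Theorem~\ref{T3}. If $\psi=ce^{i\theta}$ and $\theta_s=\tau$, the unitary substitution $\phi\mapsto e^{i\theta\sigma_3/2}\phi$ turns (\ref{zs}) into
\begin{equation}\label{frenet}
\phi_s=\M(c,\tau)\phi,\qquad\M(c,\tau)=\frac12\begin{pmatrix}-i(\lambda-\tau)&c\\-c&i(\lambda-\tau)\end{pmatrix}.
\end{equation}
It does not change the norms of the transfer matrices, and we work with (\ref{frenet}) throughout the section. Twice the largest real part of an eigenvalue of $\M(c_0(x),\tau_0(x))$ is
$$
\gamma_0(x,\lambda)=\Big|{\rm Im}\sqrt{(\lambda-\tau_0(x))^2+c_0(x)^2}\Big| ,\qquad|x|\le L .
$$
This function is positive and harmonic off the segment in (\ref{weyl}), and it vanishes on the segment. There its normal derivative on each side is $\eta/\sqrt{c_0^2-\eta^2}$. Moreover $\eta-\gamma_0$ tends to zero on the real axis and at infinity. Thus $\gamma_0=\eta-Gf_0$, with $f_0$ as in (\ref{weyl}). An elementary integration gives $8\int\eta\,f_0(x,d\lambda)=c_0(x)^2$, so (\ref{mass0}) holds. The spectrum is bounded. By Theorems~\ref{T1} and~\ref{T2}, it remains to show that, almost surely, $f_0$ is regular and (\ref{hyp}) holds.

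\begin{lemma}\label{localtime}
Almost surely, $f_0$ is regular.
\end{lemma}

\begin{proof}
We use Berman's Fourier method for local times \cite{Ber}. For an interval $I\subset[-L,L]$,
$$
\E\int_\R\Big|\int_Ie^{ip\tau_0(y)}dy\Big|^2dp\le\int_I\int_I\int_\R e^{-\delta^2p^2|y-y'|^{2\alpha}/2}\,dp\,dy\,dy'\le C|I|^{2-\alpha}.
$$
So, almost surely, the image of Lebesgue measure under $\tau_0$ has a density in $L^2$. We can then write the image of $dy$ under $y\mapsto(y,\tau_0(y))$ as $\ell_\xi(dy)\,d\xi$. By Plancherel's theorem, summing over the $2^k$ dyadic subintervals of $[-L,L]$ of generation $k$,
$$
\E\int_\R\sum_I\ell_\xi(I)^2\,d\xi\le C\,2^{-k(1-\alpha)}\longrightarrow0 .
$$
Hence $\ell_\xi$ has no atoms for almost every $\xi$. By (\ref{weyl}), $\nu_*$ is absolutely continuous and $k_\lambda$ is absolutely continuous with respect to $\ell_\xi$. So $k_\lambda$ has no atoms for $\nu_*$-almost every $\lambda$. On the other hand, all the level sets of $\tau_0$ have measure zero. Therefore $\gamma_0(y,\lambda)>0$ for almost every $y$, and $H_0(\cdot,\lambda)$ is strictly increasing for every $\lambda$. It follows that $F^-_\lambda=F^+_\lambda$.
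\end{proof}

Condition (\ref{hyp}) can fail only if the growth of the solutions of (\ref{frenet}) on one arc is cancelled on the next. Such a cancellation has to be exponentially precise, and randomness prevents it. This mechanism is known from Hager's Weyl law for non-selfadjoint operators \cite{Hag}. We omit $t=0$ and $\lambda$ from the notation.

\begin{lemma}\label{glue}
Fix $\lambda\in\HH$ and $a<y<b$ with $|y|<L$. Almost surely, as $\ep=1/n\to0$,
$$
\Lambda^\ep(a,b)\ge\Lambda^\ep(a,y)+\Lambda^\ep(y,b)-o(1).
$$
\end{lemma}

\begin{proof}
Write $\T(b,a)=\T(b,y+\ep)\,{\mathcal B}\,\T(y,a)$, so that ${\mathcal B}$ is the transfer matrix over an interval of length one in $s$. The singular value decompositions of the outer factors provide unit vectors $\vv,\ww$ such that
$$
\|\T(b,a)\|\ge\|\T(b,y+\ep)\|\,\|\T(y,a)\|\,|J|,\qquad J=\langle\ww,{\mathcal B}\vv\rangle .
$$
These vectors depend only on the values of $W$ outside $(y,y+\ep)$. It is enough to prove that, almost surely, $|J|>\ep^3$ for all small $\ep$. We may restrict ourselves to the event $|\tau_0(y)|\le M$, with $M$ fixed.

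Consider $J$ as a function of the curvature and the torsion on $[0,1]$. Let $J'[\varphi]$ be its derivative when the torsion is varied in the direction $\varphi\in C_c^\infty(0,1)$. At the constant coefficients $(c_0(y),\tau_0(y))$, with matrix $\M$, we have
$$
J=\langle\ww,e^{\M}\vv\rangle,\qquad
J'[\varphi]=\frac i2\int_0^1\varphi(s)\,\langle\ww,e^{(1-s)\M}\sigma_3e^{s\M}\vv\rangle\,ds .
$$
These numbers cannot all vanish. Otherwise, for each $s$, one nonzero linear form would annihilate both $e^{s\M}\vv$ and $\sigma_3e^{s\M}\vv$. Then $e^{s\M}\vv$ would stay on a coordinate axis, which is impossible because $c_0(y)\ne0$.

By compactness in $(\vv,\ww,\tau_0(y))$, there are $\beta>0$ and finitely many $\varphi_1,\dots,\varphi_m$ such that one of the numbers $J,J'[\varphi_1],\dots,J'[\varphi_m]$ has modulus at least $2\beta$. By continuity there is $r_0>0$ such that each of these numbers changes by at most $\beta$ when the coefficients change by at most $r_0$ in the uniform norm. Let $E_\ep$ be the event that $|\tau_0-\tau_0(y)|\le r_0$ on $[y,y+\ep]$. Almost surely it occurs for all small $\ep$, and we also have $|c_0-c_0(y)|\le r_0$ on that interval.

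If the large number is $J$, then $|J|\ge\beta$ on $E_\ep$. Consider now the event that it is $J'[\varphi_k]$. The Cameron--Martin norm of a two-sided fractional Brownian motion is a multiple of the norm of $\dot H^{\alpha+1/2}(\R)$. Hence
$$
\delta W=r\,\varphi_k\big((\cdot-y)/\ep\big)+W_k,
$$
where $r$ is a Gaussian variable independent of $W_k$, whose density is bounded by $C\ep^{-\alpha}$. The vectors $\vv,\ww$ and the value $\tau_0(y)$ are functions of $W_k$. Given $W_k$, the values of $r$ for which $E_\ep$ occurs form an interval. On this interval the projection of $dJ/dr$ on a fixed direction of the complex plane is at least $\beta$. So the set where $|J|\le\ep^3$ has length at most $2\ep^3/\beta$.

Summing over $k$, the probability that $E_\ep$ occurs, $|\tau_0(y)|\le M$ and $|J|\le\ep^3$ is at most $C\ep^{3-\alpha}$. This is summable over $\ep=1/n$, and the Borel--Cantelli lemma concludes the proof.
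\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Fix $\lambda\in\HH$ and $\theta>0$. Every $y\in[-L,L]$ has a neighbourhood in $[-L,L]$ such that, for all intervals $[a,b]$ contained in it,
\begin{equation}\label{short}
\limsup_{\ep\to0}\big|\Lambda^\ep(a,b)-(b-a)\gamma_0(y,\lambda)\big|\le\theta(b-a).
\end{equation}
Indeed, on such a neighbourhood the matrix in (\ref{frenet}) is uniformly close to the constant matrix $\M=\M(c_0(y),\tau_0(y))$. The upper bound follows from Gronwall's inequality, in a norm for which $|e^{s\M}\vv|^2\le e^{(\gamma_0+\theta/2)s}|\vv|^2$ when $s\ge0$. The lower bound is trivial if $\gamma_0(y,\lambda)=0$. Otherwise, write the system in a basis of eigenvectors of $\M$. The cone where the growing component dominates is then invariant, and in this cone the logarithm of the squared modulus of that component grows at a rate at least $\gamma_0-\theta$.

Almost surely, Lemma~\ref{glue} holds for all rational $a<y<b$ with $|y|<L$. The reverse inequality is always true. So $\Lambda^\ep$ is asymptotically additive over every finite partition of $[a,b]$ by rational points of $(-L,L)$. Choose the partition so fine that (\ref{short}) applies to each interval contained in $[-L,L]$. If $[a,b]$ reaches beyond $-L$ or $L$, choose it also so that the corresponding extreme interval meets $[-L,L]$ in a length at most $\theta$. On such an interval, $\Lambda^\ep$ and $\int\gamma_0$ differ by at most $2\eta\theta$. Letting $\theta\to0$ we get $\Lambda^\ep(a,b)\to\int_a^b\g0$, where $\g0$ stands for $\gamma_0(x,\lambda)\,dx$.

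For each $\lambda$, this holds almost surely for all rational $a<b$. By Fubini's theorem, almost surely it holds for almost every $\lambda$. Since $\Lambda^\ep$ is bounded, and is Lipschitz in $a$ and $b$ with constant $\eta$, we obtain (\ref{hyp}) for all $a<b$.
\end{proof}

\section{Further results}\label{further}

\subsection{Random filaments}

We prove Theorem~\ref{T4}. Let $\omega$ be a stationary ergodic process with $|\omega|\le K$, and let $\T(S)$ be the transfer matrix of (\ref{zs}) over $[0,S]$. The Lyapunov exponent $\gamma$ is the decreasing limit of $2^{-n}\,\E\log\|\T(2^n)\|^2$. So it is subharmonic, and $0\le\gamma\le\eta$. The second part of the next lemma is a formula of Thouless type, compare \cite{CSi}.

\begin{lemma}\label{thouless}
Let $f=\Delta\gamma/4\pi$. Then $\gamma=\eta-Gf$ and $8\int\eta\,df=\E|\omega(0)|^2$. If $\gamma>0$ almost everywhere, then for almost every $\lambda$
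$$
S^{-1}\log|\T(S)_{11}|^2\longrightarrow\gamma(\lambda)\qquad\hbox{in probability, as }S\to\infty .
$$
\end{lemma}

\begin{proof}
Let $\phi=\T(s)\e_1$ and $g=\phi_2/\phi_1$. Then
$$
g_s=i\lambda g-\tfrac12\omega-\tfrac12\bar\omega g^2,\qquad g(0)=0,\qquad
\partial_s\log|\phi_1|^2=\eta+{\rm Re}(\bar\omega g).
$$
If $\eta>K$, the disc $|g|\le K/\eta$ is invariant, so $\phi$ grows exponentially and $\phi_1$ never vanishes. By Oseledets' theorem, $\gamma$ is then the limit of the harmonic functions $S^{-1}\log|\phi_1(S)|^2$. Hence $\gamma$ is harmonic and $\gamma\ge\eta-K^2/\eta$ in the region $\eta>K$. The superharmonic function $\eta-\gamma$ is therefore bounded, and it tends to zero on the real axis. So it equals $Gf$, and $f$ is carried by $\{\eta\le K\}$.

For $\lambda=ir$ we have $2rg(s)=-\int_0^sre^{-r(s-s')}\omega(s')\,ds'+O(r^{-2})$. Since $\omega$ is continuous in mean square, $2r\,Gf(ir)\to\E|\omega(0)|^2$ as $r\to\infty$. By Fatou's lemma and dominated convergence, this limit equals $8\int\eta\,df$.

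Assume now that $\gamma>0$ almost everywhere. By the theorems of Oseledets and Fubini, almost surely the subharmonic functions $S^{-1}\log|\T(S)\e_1|^2$ converge at almost every $\lambda$, to either $\gamma$ or $-\gamma$. They are bounded in modulus by $\eta$. So the limit $u$ is subharmonic, and $|u|=\gamma$. On $\{u<0\}$, (P3) gives $-\Delta u=\Delta\gamma\ge0$. Hence $(-u)_+$ is subharmonic, again by (P3). It is at most $\eta$ and vanishes for $\eta>K$, so it is zero.

Thus, for almost every $\lambda$, the vector $\e_1$ almost surely does not lie on the Oseledets line $E^+(0)$ of the solutions that decay at $+\infty$. By the symmetry $s\mapsto-s$, which exchanges the two components, $\e_2$ does not lie on the line $E^-(0)$ of those that decay at $-\infty$. The vector $\T(S)\e_1$ therefore grows at the rate $\gamma$, and its angle with $E^-(S)$ tends to zero. The angle between $E^-(S)$ and $\e_2$ is positive, with a law that does not depend on $S$. This proves the last assertion.
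\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
By Lemma~\ref{thouless} and the ergodic theorem, $f_0$ is a soliton density and (\ref{mass0}) holds in probability. Each $k_\lambda$ is absolutely continuous. Outside a countable set of $\lambda$, which $\nu_*$ does not charge because $\Pi$ is locally bounded, $H_0(\cdot,\lambda)$ is strictly increasing. So $f_0$ is regular.

To check (\ref{hyp}), split $[a,b]$ at the points $x_j$. The upper bound for $\Lambda^\ep(a,b,0)$ follows from the submultiplicativity of the norm. For the lower bound we use the entry $(1,1)$ of the transfer matrix. Multiplying the potential by $e^{i\vartheta}$ conjugates the transfer matrix by ${\rm diag}(1,e^{i\vartheta})$, and outside $[-L,L]$ the transfer matrix is diagonal. Hence this entry is a polynomial $p$ in the variables $e^{i(\vartheta_j-\vartheta_{j+1})}$, which are independent and uniform on the circle. It is affine in each variable, and its constant term $p(0)$ is the product of the entries $(1,1)$ of the factors. For an affine function of one such variable $\zeta$, the probability that $|p_0+p_1\zeta|\le r|p_0|$ is at most $Cr$. By iteration, $\ep\log|p|\ge\ep\log|p(0)|-o(1)$ in probability. Lemma~\ref{thouless} now gives (\ref{hyp}) in probability.

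Every sequence $\ep\to0$ has a subsequence along which (\ref{hyp}) and (\ref{mass0}) hold almost surely, and Theorem~\ref{T2} applies to this subsequence.
\end{proof}

\begin{remark}
The hypothesis on the Lyapunov exponent holds for a large class of processes. Let the restrictions of $\omega$ to consecutive unit intervals, with a uniformly distributed origin, be independent and identically distributed. Assume that the support of their law in $L^2(0,1)$ contains the zero function and some other function, whose transfer matrix we call ${\mathcal B}$. If $\gamma(\lambda)=0$, Furstenberg's theorem \cite{Fur} gives a probability measure on the projective line that is invariant under both transfer matrices. The matrix of the zero function is diagonal and loxodromic, so this measure is carried by $\e_1$ and $\e_2$. Then one of the entries of ${\mathcal B}(\lambda)$ vanishes. These entries are nonzero entire functions, and so $\gamma>0$ outside a discrete set.
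\end{remark}

\subsection{On the ill-posedness of the equations of Betchov}

Although (\ref{betchov}) is ill-posed, the limit found in Theorem~\ref{T3} depends continuously on the initial torsion. This selects one global evolution for every continuous initial torsion.

\begin{corollary}\label{noise}
In the setting of Theorem~\ref{T3}, let $\bar f$ be the solution given by Theorem~\ref{T1} for the density (\ref{weyl}) with $\tau_0=\bar\tau$. Then, almost surely, for all $t$ and $a<b$,
$$
\lim_{\delta\to0}\,\lim_{\ep\to0}\int_a^bc^\ep(x/\ep,t/\ep)^2\,dx=8\int_a^b\!\int_\HH\eta\,\bar f(x,t,d\lambda)\,dx ,
$$
where $\delta\to0$ along any fixed sequence. If $\bar\tau$ is constant, the right hand side is $\int_a^bc_0(x-2\bar\tau t)^2\,dx$, with $c_0=0$ outside $[-L,L]$.
\end{corollary}

\begin{proof}
As $\delta\to0$, the functions $H_0$ converge locally uniformly. By Theorem~\ref{T1} {\it ii)}, the measures $\nu(x,t)$ and $\nu_*-\nu(x,t)$ converge vaguely. The total mass $8\int\eta\,d\nu_*=\int c_0^2$ does not depend on $\delta$, so $\int\eta\,d\nu(x,t)$ converges, as in Subsection~\ref{curvature}.

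If $\bar\tau$ is constant, take $\nu=\nu(x-2\bar\tau t,0)$. Then $H=H_0(x-2\bar\tau t)-2(\xi-\bar\tau)\eta t$, and the last term vanishes on the support of $\nu_*$. So $\nu$ satisfies (\ref{int}), and it is the solution.
\end{proof}

Take, for instance, $\bar\tau=0$ and $c_0$ analytic and not constant near some point. The system (\ref{betchov}) predicts that the profile $c^2$ starts to change at once, with $(c^2)_{tt}=-(c^2(c^2)_x)_x$ at $t=0$. Corollary~\ref{noise} shows that, with an arbitrarily small noise, the profile stays frozen for all times, up to an error that vanishes with the noise. This agrees with the picture, proposed in \cite{Gel}, of the developed modulational instability as a gas of solitons at rest.

Our method does not identify the limit $\ep\to0$ for a fixed torsion of class $C^1$. In that case $k_\lambda$ has atoms in general, $f_0$ need not be regular, and we cannot exclude that $A+B>0$ in Subsection~\ref{spectrum}. We leave this case open.

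\subsection{Self-similar solutions}

The solution of \cite{GRV} that starts from two half lines is self-similar in the variable $s/\sqrt t$. The analogous problem here is the junction of two homogeneous gases, such as two helices in the setting of Corollary~\ref{noise} with $\tau_0$ piecewise constant. At the level of (\ref{int}), its solution is self-similar in the variable $x/t$.

\begin{proposition}
Under the hypothesis of Theorem~\ref{T1} iii), assume that $f_0(x)$ is constant in $x$ on each of the intervals $(-L,0)$ and $(0,L)$. Then $f(x,t)$ depends only on $x/t$ in the region $t>0$, $|x|+8Rt<L$.
\end{proposition}

\begin{proof}
Fix $(x,t)$ in this region and $0<\rho<1$, and set
$$
H^\rho=H_0(0)+\rho^{-1}\big(H(\rho x,\rho t)-H_0(0)\big).
$$
The function $H_0(y)-H_0(0)$ is positively homogeneous of degree one in $y$ for $|y|\le L$. So, for these $y$,
$$
|H^\rho-H_0(y)|=\rho^{-1}|H(\rho x,\rho t)-H_0(\rho y)|
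$$
is subharmonic. By (\ref{cone}), $H_0(-L)\le H^\rho\le H_0(L)$ in $D$. For $y>L$, we therefore have in $D$ that $|H^\rho-H_0(y)|=|H^\rho-H_0(L)|+\eta(y-L)$, which is subharmonic. The same holds for $y<-L$. Outside $\{|\lambda|\le R_0\}$, the function $H^\rho-H_0(y)$ is harmonic. Thus Lemma~\ref{key} applies with $A=H^\rho=-B$. Since $\eta(x-2\xi t)-H^\rho$ is the potential of a signed measure, $H^\rho$ solves (\ref{int}) at $(x,t)$. By uniqueness $H^\rho=H(x,t)$, and it remains to differentiate in $x$.
\end{proof}

\end{document}
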